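\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{microtype}
\usepackage{mathtools}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sign}{sign}

\newcommand{\Reals}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\Torus}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{coro}{Corollary}

\title{A sharp waist inequality for families of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that on an $n$-manifold with Ricci curvature at least $1$, every odd family of continuous functions with $(Cn/d)^d$ parameters has a zero set all of whose neighborhoods are, up to $\epsilon$, as large as those of a central hyperplane in a Gaussian space of variance $1/d$. Nonnegative Ricci curvature, a diameter bound and a logarithmic Sobolev inequality suffice. For superpolynomial and subexponential $p$, this yields an asymptotic L\'evy--Gromov comparison for the $p$-widths and determines the $p$-widths of round spheres and cubical tori asymptotically.
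\end{abstract}
\maketitle

\section{Introduction}
A marinade soaks only a distance $t$ into a roast, starting from wherever the knife has passed. Suppose that the cook knows a $p$-parameter family of ways to carve the roast into two portions. How much of the meat does the marinade reach for the best of these cuts? For a spherical roast and $p=1$ the answer is L\'evy's isoperimetric inequality, the codimension one case of Gromov's waist theorem~\cite{gro}. Hubard and Aronov end their paper on convex equipartitions~\cite{ha} by asking for comparison waist inequalities on positively curved manifolds with normalized volume, and about other variational problems on the space of cycles. We prove such an inequality for families of hypersurfaces with many parameters.

Throughout, $M$ is a closed connected Riemannian manifold, $\mu$ is its volume normalized to be a probability measure, $A+t$ is the closed $t$-neighborhood of $A$, and $\Phi$ is the standard normal distribution function. An \emph{odd family} over a space $X$ with an involution $z\mapsto -z$ is a continuous function $(z,x)\mapsto f_z(x)$ on $X\times M$ with $f_{-z}=-f_z$.

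\begin{theorem}\label{main}
For every $\epsilon>0$ there is a constant $C$ with the following property. Let $M$ have dimension $n$ and $\Ric\geq 1$, let $1\leq d\leq n$ be a real number, and let $p\geq (Cn/d)^d$. Then every odd family over $\Sphere^p$ has a member $f_z$ such that
\begin{equation}\label{eq:waist}
\mu\bigl(f_z^{-1}(0)+t\bigr)\geq 2\Phi\bigl(t\sqrt d\bigr)-1-\epsilon\qquad\text{for all }t\geq0 .
\end{equation}
\end{theorem}

The number $(Cn/d)^d$ is roughly the dimension of the space of polynomials of degree $d$ in $n$ variables. We will see that for $1\ll d\ll n$ the factor $\sqrt d$ cannot be replaced by $1.01\sqrt d$, or by any other larger multiple.

We obtain theorem~\ref{main} from a statement in which neither the dimension nor positive curvature appears. Call $M$ a \emph{$(\kappa,D)$-manifold} if $\Ric\geq0$, its diameter is at most $D$, and every Lipschitz $f$ with $\int f^2d\mu=1$ satisfies
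\begin{equation}\label{eq:lsi}
\Ent(f^2):=\int f^2\log f^2\,d\mu\leq\frac2\kappa\int|\nabla f|^2d\mu .
\end{equation}
An $n$-manifold with $\Ric\geq1$ is a $(1,\pi\sqrt n)$-manifold by the theorems of Bakry--\'Emery and Myers. So is the flat torus $\Torus^n=(\Reals/2\pi\ZZ)^n$, because \eqref{eq:lsi} holds on the unit circle with $\kappa=1$ and passes to products \cite[chapter 5]{bgl}. A finite simplicial complex $X$ with a free simplicial involution has \emph{height at least $p$} if the class $w_1\in H^1(X/\pm;\ZZ_2)$ of the double cover satisfies $w_1^p\neq0$. The sphere $\Sphere^p$ is an example.

\begin{theorem}\label{extra}
For every $\epsilon>0$ there is a constant $C$ with the following property. Let $M$ be a $(1,D)$-manifold, let $d\geq1$, and let $X$ have height at least $p$, where
\begin{equation}\label{eq:p}
p\geq\bigl(C(1+D^2/d)\bigr)^d .
\end{equation}
Then every odd family over $X$ has a member that satisfies \eqref{eq:waist}.
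\end{theorem}

Our main application is to the volume spectrum. A \emph{$p$-sweepout} is a family of sets of finite perimeter $E_z\subset M$, indexed by a complex of height at least $p$ and continuous in $L^1$, with $E_{-z}=M\setminus E_z$. One also requires the area of $\partial E_z$ in a ball to tend to zero uniformly with the radius. The \emph{$p$-width} $\omega_p(M)$ is the infimum of $\sup_z\area(\partial E_z)$ over all $p$-sweepouts; see \cite{mn,lmn}.

\begin{theorem}\label{widths}
For every $\epsilon>0$ there is a $\delta>0$ with the following property. Let $n\geq 2$ and $n^{1/\delta}\leq p\leq e^{\delta n}$, and put
\[
d=\frac{\log p}{\log(n/\log p)} .
\]
Then every $(1,\pi\sqrt n)$-manifold satisfies
\[
\frac{\omega_p(M)}{\vol(M)}\geq(1-\epsilon)\sqrt{\frac d{2\pi}} .
\]
For the round $n$-sphere with $\Ric=1$ and for $\Torus^n$, the left side is at most $(1+\epsilon)\sqrt{d/2\pi}$.
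\end{theorem}

After rescaling, this says that when $\log n\ll\log p\ll n$,
\[
\omega_p(\Sphere^n)\sim\sqrt d\,\vol(\Sphere^{n-1}),\qquad
\omega_p(\Reals^n/\ZZ^n)\sim\sqrt{2\pi d},
\]
and that $n$-manifolds with $\Ric\geq n-1$ obey the comparison
\begin{equation}\label{eq:comparison}
\frac{\omega_p(M)}{\vol(M)}\geq(1-o(1))\frac{\omega_p(\Sphere^n)}{\vol(\Sphere^n)} .
\end{equation}
The proofs combine the heat flow with equivariant Morse theory.

We now place these results among earlier ones. For $p=1$, inequality \eqref{eq:comparison} holds with no error by the L\'evy--Gromov inequality, whose Gaussian form is due to Bakry and Ledoux~\cite{bl}. Gromov~\cite{gro} and Guth~\cite{guth} showed that on a fixed manifold $\omega_p$ grows like $p^{1/n}$. Liokumovich, Marques and Neves~\cite{lmn} proved the corresponding Weyl law, without identifying its constant. Glynn-Adey and Liokumovich~\cite{gl} gave upper bounds under $\Ric\geq0$, with constants that depend on $n$. Sharp values of $\omega_p$ for large $p$ have been found on surfaces: by Chodosh and Mantoulidis~\cite{cm} for $\Sphere^2$, by Marx-Kuo~\cite{mk} for the hemisphere, and by Sun~\cite{sun} for flat tori. Our results concern the opposite regime of high dimension.

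The integrand that we use is Bobkov's~\cite{bob}, and its second variation is at the heart of \cite{bl} and \cite{bm}. Replacing sweepouts by odd families of functions is familiar from the Allen--Cahn theory of Gaspar and Guaraco~\cite{gg}. What we add is a bound on the Morse index of functionals built from Bobkov's integrand, and a functional of this kind that sees all the neighborhoods at once.

\section{Heat Flow}
In this section $\Ric\geq0$. Let $P_s=e^{s\Delta}$ be the heat semigroup; recall that $|\nabla P_su|\leq P_s|\nabla u|$. Integrals over $M$ are taken with respect to $\mu$ unless another measure is shown, and $|\nabla^2u|$ is the Hilbert--Schmidt norm of the Hessian. Put $\varphi=\Phi'$ and $I=\varphi\circ\Phi^{-1}$, so that $II''=-1$.

The first two inequalities below are due to Bakry and Ledoux; see \cite{bl} and \cite[sections 8.5 and 8.6]{bgl}. The third is the HWI inequality of Otto and Villani \cite[corollary 20.13]{v08}, with the Wasserstein distance bounded by the diameter.

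\begin{fact}\label{fact}
Let $E\subset M$ have finite perimeter, let $\sigma>0$, and put $v=P_{\sigma^2/2}1_E$. Then
\[
\sigma|\nabla v|\leq I(v)\qquad\text{and}\qquad\int I(v)\leq\sigma\,\frac{\area(\partial E)}{\vol(M)} .
\]
If $M$ has diameter at most $D$ and $f$ is Lipschitz with $\int f^2=1$, then
\begin{equation}\label{eq:hwi}
\Ent(f^2)\leq 2D\|\nabla f\|_2 .
\end{equation}
\end{fact}

\subsection{From Lipschitz to tame}
A lower Ricci bound gives no pointwise control of second derivatives. The following weak control will be enough.

\begin{lemma}\label{lem:smooth}
Let $u$ be $1$-Lipschitz, let $\tau>0$, and put $\bar u=\frac1\tau\int_\tau^{2\tau}P_su\,ds$. Then $|\nabla\bar u|\leq1$, $\|u-\bar u\|_2\leq\sqrt{2\tau}$, and every Lipschitz $g$ satisfies
\[
\int|\nabla^2\bar u|^2g^2\leq4\int|\nabla g|^2+\frac1\tau\int g^2 .
\]
\end{lemma}
\begin{proof}
Write $u_s=P_su$. We have $|\nabla u_s|\leq1$, and $\|u-u_s\|_2^2\leq s\|\nabla u\|_2^2$ by the spectral theorem. This proves the first two claims. Bochner's formula gives $(\Delta-\partial_s)|\nabla u_s|^2\geq2|\nabla^2u_s|^2$. Multiply by $g^2$ and integrate by parts on $M\times[\tau,2\tau]$. With $A=\iint|\nabla^2u_s|^2g^2$ we get
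\[
2A\leq\int g^2+4\iint|\nabla^2u_s|\,|g|\,|\nabla g|\leq\int g^2+A+4\tau\int|\nabla g|^2 .
\]
By convexity, $\int|\nabla^2\bar u|^2g^2\leq A/\tau$.
\end{proof}

Note that $u\mapsto\bar u$ is linear, does not increase the supremum norm, and is continuous from $C^0(M)$ to $C^2(M)$. For $B\geq2$, we call a smooth function $v$ \emph{$B$-tame} if
\[
\frac1B\leq v\leq1-\frac1B,\qquad|\nabla v|\leq B,\qquad\int|\nabla^2v|^2g^2\leq B\int\bigl(|\nabla g|^2+g^2\bigr)
\]
for all Lipschitz $g$. The $B$-tame functions form a convex set.

\section{The Idea}
All our lower bounds come from the following statement, in which distances are scaled so that the Gaussian to be reached is the standard one.

\begin{theorem}\label{lip}
For every $\epsilon\in(0,1)$ there is a constant $C$ with the following property. Let $M$ be a $(\kappa,D)$-manifold with $0<\kappa\leq2$, and let $X$ have height at least $p$, where
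\[
p\geq\bigl(C(2+\kappa^2D^2)\bigr)^{(1+\epsilon)/\kappa} .
\]
Then every odd family of $1$-Lipschitz functions over $X$ has a member $u_z$ with
\[
\mu(|u_z|>t)\leq2\Phi(-t)+\epsilon\qquad\text{for all }t\geq0 .
\]
\end{theorem}

The Borsuk--Ulam theorem provides a member orthogonal to the first $p$ eigenfunctions of the Laplacian. This bounds its variance, but not the shape of its distribution. To control the shape we use Bobkov's integrand
\[
q(v)=\sqrt{I(v)^2+|\nabla v|^2},\qquad v\colon M\to(0,1).
\]
We encode $u$ by smoothed indicators $v_t^\pm$ of the sets $\{\pm u>t\}$, for $t\geq0$. The Lipschitz condition becomes $-\partial_tv_t^\pm\geq q(v_t^\pm)$, and changing the sign of $u$ exchanges $v^+$ and $v^-$. For a pair that is \emph{fixed} by this exchange, the relation $v_0^++v_0^-=1$ forces $v_0^\pm\equiv\frac12$. The differential inequality then gives $v_t^\pm\leq\Phi(-t)$ pointwise, which is the bound we want.

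So we build a functional that is negative on counterexamples and nonnegative on fixed pairs. Its second variation is bounded below by $\int(|\nabla h|^2-h^2)$, except for a weight and one missing direction of the gradient. We show that despite these two defects its Morse index is everywhere less than $p$. The set where it is negative is then too thin to receive an equivariant map from $X$.

Before giving the details we draw the consequences.

\begin{proof}[Proof of theorems~\ref{main} and~\ref{extra}]
Assume $\epsilon<1$. Put $\kappa=(1+\epsilon)/d$ and divide all distances by $\sqrt\kappa$. The result is a $(\kappa,D')$-manifold with $\kappa^2D'^2=\kappa D^2\leq2D^2/d$. Apply theorem~\ref{lip} and scale back. Under \eqref{eq:p}, every odd family of $1$-Lipschitz functions on $M$ has a member with
\begin{equation}\label{eq:lip}
\mu(|u_z|\leq t)\geq2\Phi\Bigl(t\sqrt{d/(1+\epsilon)}\Bigr)-1-\epsilon\geq2\Phi(t\sqrt d)-1-2\epsilon
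\end{equation}
for all $t\geq0$. Given an arbitrary odd family $f$ and an integer $k\geq 1$, put
\[
u^k_z(x)=\sign f_z(x)\cdot\min_{y\in M}\bigl(\dist(x,y)+k|f_z(y)|\bigr).
\]
The minimum is continuous in $(z,x)$, is $1$-Lipschitz in $x$, and vanishes where $f$ does. A geodesic between points of opposite signs meets the zero set. Hence $u^k$ is an odd family of $1$-Lipschitz functions. Let $z_k$ satisfy \eqref{eq:lip} for this family, and pass to a subsequence with $z_k\to z$.

If $|u^k_{z_k}(x)|\leq t$ for infinitely many $k$, then for those $k$ there are points $y_k$ with $\dist(x,y_k)\leq t$ and $|f_{z_k}(y_k)|\leq t/k$. Thus $x\in f_z^{-1}(0)+t$. Fatou's lemma gives \eqref{eq:waist} with $2\epsilon$ in place of $\epsilon$, which proves theorem~\ref{extra}. Theorem~\ref{main} is the case $D=\pi\sqrt n$.
\end{proof}

\begin{coro}\label{cor:width}
For every $\epsilon>0$ there is a constant $C$ such that, if $M$ is a $(1,D)$-manifold, $d\geq1$, and \eqref{eq:p} holds, then $\omega_p(M)\geq(1-\epsilon)\sqrt{d/2\pi}\,\vol(M)$.
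\end{coro}
\begin{proof}
Given a $p$-sweepout, put $\sigma=\epsilon^{1/3}/\sqrt d$ and
\[
U_z=\sigma\,\Phi^{-1}\bigl(P_{\sigma^2/2}1_{E_z}\bigr)\in[-\infty,\infty].
\]
Truncate $U_z$ at $\pm T$, where $2\Phi(-T\sqrt d)<\epsilon$. By fact~\ref{fact} this gives an odd family of $1$-Lipschitz functions. By \eqref{eq:lip}, some $z$ has $\mu(|U_z|\leq t)\geq2\Phi(t\sqrt d)-1-3\epsilon$ for all $t\geq0$. Let $Z$ be a standard normal variable. Since $\varphi$ is even and decreases on $[0,\infty)$, fact~\ref{fact} gives
\begin{align*}
\frac{\area(\partial E_z)}{\vol(M)}&\geq\frac1\sigma\int\varphi(U_z/\sigma)
\geq\frac1\sigma\Bigl(\EE\,\varphi\Bigl(\frac Z{\sigma\sqrt d}\Bigr)-3\epsilon\varphi(0)\Bigr)\\
&=\sqrt{\frac d{2\pi}}\Bigl(\frac1{\sqrt{1+\epsilon^{2/3}}}-3\epsilon^{2/3}\Bigr).
\end{align*}
The last factor tends to $1$ as $\epsilon\to0$.
\end{proof}

The appendix constructs sweepouts that match this bound and completes the proof of theorem~\ref{widths}. They also show that the factor $\sqrt d$ in \eqref{eq:waist} is sharp. Indeed, a $1$-Lipschitz function is at most $t$ in absolute value on the $t$-neighborhood of its zero set. A larger factor in \eqref{eq:waist} would therefore pass to \eqref{eq:lip}, and then to the corollary.

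\section{Counting Lemmas}
The \emph{index} of a quadratic form is the least codimension of a subspace on which it is nonnegative. The index is subadditive, and it does not increase when the form is pulled back by a linear map. In this section $M$ is a $(\kappa,D)$-manifold with $0<\kappa\leq2$, and forms are defined on $C^\infty(M)$. Constants denoted by $C$ may change from line to line, but they never depend on $M$, its dimension, $\kappa$ or $D$.

The first lemma handles the weight. We differentiate $L^r$ norms in $r$, in the manner of Gross and of Aida and Stroock~\cite{as}. The point is that the weight does not affect the leading term for large $r$.

\begin{lemma}\label{lemma1}
For all $1<\lambda<\Lambda\leq2$ and $B\geq1$ there is a constant $C$ with the following property. Let $W$ be a smooth function such that $1/B\leq W\leq B$ and $\int|\nabla W|^2g^2\leq B\int(|\nabla g|^2+g^2)$ for all smooth $g$. Then the form $\int W(|\nabla g|^2-\lambda g^2)$ has index at most $\bigl(C(2+\kappa^2D^2)\bigr)^{\Lambda/\kappa}$.
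\end{lemma}
\begin{proof}
Put $d\nu=Wd\mu$ and $V=|\nabla\log W|^2$, so that
\[
\int Vg^2d\nu\leq B^3\int(|\nabla g|^2+g^2)\,d\nu .
\]
Let $\lambda'=(\lambda+\Lambda)/2$, and choose $\delta>0$ with $\lambda'-\delta B^3\geq\lambda(1+\delta B^3)$. Let $H$ be the elliptic operator on $L^2(\nu)$ with quadratic form $\int(|\nabla g|^2+\delta Vg^2)\,d\nu$, and let $S$ be the span of its eigenfunctions with eigenvalues at most $\lambda'$. By the choice of $\delta$, our form is nonnegative on $S^\perp$. It remains to bound $\dim S$.

Fix a nonzero $g\in S$, and put $g_k=(H/\Lambda)^kg$ and $G=\bigl(\sum_{k\geq0}g_k^2\bigr)^{1/2}$. The $g_k$ decay geometrically in the finite dimensional space $S$. So $G$ is Lipschitz, $|g|\leq G$, and $\|G\|_{L^2(\nu)}\leq C\|g\|_{L^2(\nu)}$. By the Cauchy--Schwarz inequality,
\[
\sum_kg_kHg_k=\Lambda\sum_kg_kg_{k+1}\leq\Lambda G^2\qquad\text{and}\qquad|\nabla G|^2\leq\sum_k|\nabla g_k|^2 .
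\]
Let $r\geq2$. Multiply the first inequality by $G^{r-2}$, integrate by parts, and use the second:
\[
(r-1)\int G^{r-2}|\nabla G|^2d\nu+\delta\int VG^rd\nu\leq\Lambda\int G^rd\nu .
\]
Let $h$ be $G^{r/2}$ normalized in $L^2(\nu)$. The last inequality implies
\[
\int|\nabla h|^2d\nu\leq\frac{\Lambda r^2}{4(r-1)}\leq\frac{\Lambda(r+2)}4,\qquad\int Vh^2d\nu\leq\frac\Lambda\delta .
\]
The function $f=\sqrt W\,h$ has $\int f^2d\mu=1$, and $\nabla f=\sqrt W(\nabla h+\frac12h\nabla\log W)$. Therefore $\|\nabla f\|_{L^2(\mu)}\leq\frac12\sqrt{\Lambda r}+C$. From \eqref{eq:lsi} and \eqref{eq:hwi} we obtain
\[
\Ent(f^2)\leq\min\Bigl\{\frac{\Lambda r+C\sqrt r}{2\kappa},\ CD\sqrt r\Bigr\}.
\]
On the other hand,
\[
\frac d{dr}\log\|G\|_{L^r(\nu)}=\frac1{r^2}\int h^2\log h^2\,d\nu\leq\frac{\Ent(f^2)+\log B}{r^2} .
\]
Integrate this over $[2,\infty)$, using the first entropy bound up to $r_1=2+\kappa^2D^2$ and the second beyond it. Since $D/\sqrt{r_1}\leq1/\kappa$ and $\kappa\leq2$,
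\[
\log\frac{\|G\|_\infty}{\|G\|_{L^2(\nu)}}\leq\frac\Lambda{2\kappa}\log r_1+\frac C\kappa .
\]
Thus $\|g\|_\infty^2\leq A\|g\|^2_{L^2(\nu)}$ for every $g\in S$, where $A=(Cr_1)^{\Lambda/\kappa}$. An orthonormal basis $(e_i)$ of $S$ then satisfies $\sum e_i(x)^2\leq A$ at each point. Integrating against $\nu$ gives $\dim S\leq BA$. The factor $B$ is absorbed into $C$ because $\Lambda/\kappa\geq\frac12$.
\end{proof}

The second lemma handles the missing direction. On a thin slab between two level sets of $v$, a small correction of a variation $h$ removes the part of its gradient that the second variation does not see. Write
\[
q_v''(h)=\frac{d^2}{ds^2}\Big|_{s=0}q(v+sh),\qquad\|h\|_*^2=\int\bigl(h^2+|\nabla h|^2+|\nabla^2h|^2\bigr).
\]

\begin{lemma}\label{lemma2}
For all $\epsilon\in(0,1)$, $B\geq2$ and $\eta>0$ there is a constant $C$ with the following property. Let $v$ be $B$-tame, and let $w$ be smooth with $0\leq w\leq B$ and $|\nabla w|\leq B(1+|\nabla^2v|)$. Then the form
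\[
Q(h)=\int w\,q_v''(h)+2\eta\|h\|_*^2
\]
has index at most $\bigl(C(2+\kappa^2D^2)\bigr)^{(1+\epsilon)/\kappa}$.
\end{lemma}
\begin{proof}
The function $q=q(v)$ is the length of the vector $Y=(I(v),\nabla v)$, and $1/C\leq q\leq C$. Along $v+sh$ we have $Y'=(I'(v)h,\nabla h)$ and $\langle Y,Y''\rangle=II''h^2=-h^2$. Put
\[
c=c(h)=\frac{\langle Y,Y'\rangle}{q^2}=\frac{I(v)I'(v)h+\langle\nabla v,\nabla h\rangle}{q^2},
\]
which is linear in $h$. Then
\begin{equation}\label{eq:second}
q_v''(h)=\frac{|Y'-cY|^2-h^2}q\geq\frac{|\nabla h-c\nabla v|^2-h^2}q .
\end{equation}
We have $|c|\leq C(|h|+|\nabla h|)$ and
\[
|\nabla c|\leq C|\nabla^2h|+C(1+|\nabla^2v|)(|h|+|\nabla h|).
\]
Tameness, applied with $g=h$ and with $g=|\nabla h|$, now gives
\begin{equation}\label{eq:c}
\int\bigl(c^2+|\nabla c|^2\bigr)\leq C\|h\|_*^2 .
\end{equation}

Let $\ell>0$ be a small number, to be fixed below. Take a finite smooth partition of unity $(\chi_i)$ on $[0,1]$, with $\chi_i$ supported within distance $\ell$ of a point $\xi_i\in[0,1]$. Define
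\[
h_i=h-(v-\xi_i)c,\qquad\text{so that}\qquad\nabla h_i=(\nabla h-c\nabla v)-(v-\xi_i)\nabla c .
\]
Put $\theta=\epsilon/3$ and $\lambda=(1+\theta)^2<1+\epsilon$. Apply $|a+b|^2\leq(1+\theta)|a|^2+(1+\frac1\theta)|b|^2$ to $\nabla h_i$ and to $h=h_i+(v-\xi_i)c$. Wherever $\chi_i(v)\neq0$, we get
\[
|\nabla h-c\nabla v|^2-h^2\geq\frac{|\nabla h_i|^2-\lambda h_i^2}{1+\theta}-\frac{2\ell^2}\theta\bigl(c^2+|\nabla c|^2\bigr).
\]
Multiply by $w\chi_i(v)/q$, sum over $i$ and integrate. By \eqref{eq:c} we can fix $\ell=\ell(\epsilon,B,\eta)$ so that the last term contributes at least $-\eta\|h\|_*^2$. By \eqref{eq:c} again, there is $\eta'=\eta'(\epsilon,B,\eta)>0$ with $\eta'\sum_i\int|\nabla h_i|^2\leq\eta\|h\|_*^2$. Together with \eqref{eq:second} this gives
\[
Q(h)\geq\frac1{1+\theta}\sum_i\int W_i\bigl(|\nabla h_i|^2-\lambda h_i^2\bigr),\qquad W_i=\frac{w\chi_i(v)}q+\eta' .
\]
Here $1/C\leq W_i\leq C$ and $|\nabla W_i|\leq C(1+|\nabla^2v|)$. Since $v$ is tame, lemma~\ref{lemma1} applies to each $W_i$ with $\Lambda=1+\epsilon$. The maps $h\mapsto h_i$ are linear and there are at most $C$ of them, so the lemma follows.
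\end{proof}

\section{Equivariant Topology}
The next lemma takes the place of the Borsuk--Ulam theorem.

\begin{lemma}\label{top}
Let $\Pi$ be a convex polytope with an affine involution. Let $F$ be a smooth invariant function on $\Pi$ that is nonnegative at the fixed points and whose Hessian has index at most $N$ at every point. If a complex $X$ of height at least $p$ maps equivariantly to $\{F<0\}$, then $p\leq N$.
\end{lemma}
\begin{proof}
We work in the affine hull of $\Pi$. After a slight contraction toward the barycenter, which is fixed, the image of $X$ lies in the interior. Write $\Pi=\bigcap\{l_i\geq0\}$ with an invariant finite set of affine functions $l_i$ that take values in $(0,1]$ on the interior. For small $s>0$ the function $G=F-s\sum\log l_i$ is less than some $c<0$ on the image of $X$. It is invariant, and its sublevel sets are compact subsets of the interior. Since $G\geq F$, the involution is free on $\{G<0\}$, so $\{G<0\}/\pm$ is a manifold.

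The Hessian of $-\sum\log l_i$ is positive definite. Hence at every point the Hessian of $G$ is positive definite on a subspace of codimension at most $N$. On a compact set this property survives $C^2$-small perturbations. So on the quotient we may perturb $G$ to be a Morse function on $\{G\leq c/3\}$, with critical points of index at most $N$ there. The sublevel set at a regular value close to $c/2$ is then homotopy equivalent to a complex of dimension at most $N$, and it contains the image of $X/\pm$. The class $w_1$ is pulled back from this set, so $w_1^{N+1}=0$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{lip}]
Suppose that for every $z$ there is a $t\geq0$ with $\mu(|u_z|>t)>2\Phi(-t)+\epsilon$. We will bound $p$. All the constants chosen below depend only on $\epsilon$.

\smallskip
\emph{Choice of constants.} Fix $R\geq2$ with $2\Phi(1-R)\leq\epsilon/4$, and truncate the functions $u_z$ at $\pm R$. Replacing $t$ by $\min(t,R-1)$, we find for every $z$ a $t\in[0,R-1]$ with
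\begin{equation}\label{eq:bad}
\mu(|u_z|>t)\geq2\Phi(-t)+3\epsilon/4 .
\end{equation}
Since $2\Phi(-t)\geq1-t$, this forces $t\geq3\epsilon/4$.

Fix $\sigma\in(0,1)$ with $(R+2)^2\sigma^2\leq(\epsilon/4)(\epsilon/8)^2$. Put $\alpha=1-\sigma$, so that $\alpha^2+\sigma^2<1$. Let $\bar u_z$ be given by lemma~\ref{lem:smooth} with $\tau=\sigma^2/2$. By that lemma and the chain rule, there is $B\geq1/\Phi(-2R/\sigma)$ such that all the functions $\Phi((\pm\alpha\bar u_z-s)/\sigma)$ with $0\leq s\leq R$ are $B$-tame. Finally, fix an integer $m$ so large that $\rho=R/m$ satisfies
\[
\rho\leq\frac\epsilon8,\qquad\rho\max_{[1/B,\,1-1/B]}|I'|\leq1,\qquad e^{-2R\rho/\sigma^2}\geq\sqrt{\alpha^2+\sigma^2} .
\]

Let $\mathcal C$ be the convex set of tuples $v=(v_j^+,v_j^-)_{0\leq j\leq m}$ of $B$-tame functions with $v_0^++v_0^-=1$. Exchanging the signs is an affine involution of $\mathcal C$. The formula
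\[
\Psi(z)_j^\pm=\Phi\Bigl(\frac{\pm\alpha\bar u_z-j\rho}\sigma\Bigr)
\]
defines an equivariant map $\Psi\colon X\to\mathcal C$, continuous in the $C^2$ norm. For $v\in\mathcal C$ put
\begin{align*}
r_j^\pm&=v_{j+1}^\pm-v_j^\pm+\rho\,q(v_j^\pm),&&0\leq j<m,\\
L_j&=\int(v_j^++v_j^-)-2\Phi(-j\rho),&&1\leq j\leq m .
\end{align*}

\smallskip
\emph{On the image of $\Psi$, all $r_j^\pm\leq0$ and some $L_j\geq\epsilon/4$.} Write $v_j^\pm=\Phi(y)$, so that $v_{j+1}^\pm=\Phi(y-\rho/\sigma)$. Both arguments lie in $[-2R/\sigma,2R/\sigma]$, where $\log\varphi$ has slope at most $2R/\sigma$ in absolute value. As $|\nabla y|\leq\alpha/\sigma$,
\[
v_j^\pm-v_{j+1}^\pm\geq\frac\rho\sigma\,\varphi(y)\,e^{-2R\rho/\sigma^2}\geq\rho\,\varphi(y)\sqrt{1+|\nabla y|^2}=\rho\,q(v_j^\pm).
\]
For the second claim, let $x$ have law $\mu$, let $Z$ be an independent standard normal variable, and put $Y=\alpha\bar u_z(x)+\sigma Z$. Then $\int(v_j^++v_j^-)=\PP(|Y|>j\rho)$. The $L^2$ norm of $Y-u_z(x)$ is at most $(R+2)\sigma$, so $\PP(|Y-u_z(x)|>\epsilon/8)\leq\epsilon/4$. Take $t$ from \eqref{eq:bad} and $j\in\{1,\dots,m\}$ with $t-\epsilon/4\leq j\rho\leq t-\epsilon/8$. Then
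\[
\PP(|Y|>j\rho)\geq2\Phi(-t)+\epsilon/2\geq2\Phi(-j\rho)+\epsilon/4 .
\]

\smallskip
\emph{At a fixed point of $\mathcal C$, for every $j$,}
\begin{equation}\label{eq:fixed}
L_j\leq2^{m+1}\sum_{i<m}\int\max(r_i^+,0).
\end{equation}
Here $v_j^+=v_j^-=:v_j$ and $v_0\equiv\frac12$. The map $T(s)=s-\rho I(s)$ is nondecreasing and $2$-Lipschitz on $[1/B,1-1/B]$. Since $q(v_j)\geq I(v_j)$, we have $v_{j+1}\leq T(v_j)+r_j^+$. The numbers $b_j=\Phi(-j\rho)$ lie in the same interval, and $T(b_j)=b_j-\rho\varphi(j\rho)\leq b_{j+1}$. Therefore
\[
\max(v_{j+1}-b_{j+1},0)\leq2\max(v_j-b_j,0)+\max(r_j^+,0).
\]
As $v_0=b_0$, induction and integration give \eqref{eq:fixed}.

\smallskip
\emph{The functional.} Fix a smooth convex function $\beta\colon\Reals\to[0,\infty)$ that vanishes exactly on $(-\infty,0]$. Put $K=m2^{m+1}$ and
\[
F(v)=\sum_{j,\pm}\int\beta(Kr_j^\pm)+\eta\sum_{j,\pm}\|v_j^\pm\|_*^2-\sum_j\beta(L_j).
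\]
This functional is invariant. Tame functions have $\|v_j^\pm\|_*^2\leq1+B^2+B$, so we can fix $\eta>0$ such that the middle term is less than $\beta(\epsilon/4)$ on $\mathcal C$. Then $F<0$ on the image of $\Psi$. At a fixed point, \eqref{eq:fixed} and Jensen's inequality give $\beta(L_j)\leq\frac1m\sum_i\int\beta(Kr_i^+)$ for each of the $m$ values of $j$. So $F\geq0$ at the fixed points.

\smallskip
\emph{Its index.} Let $v\in\mathcal C$, and let $h=(h_j^\pm)$ be a variation that satisfies the $m$ linear conditions $\int(h_j^++h_j^-)=0$, $1\leq j\leq m$. The last sum in $F$ is constant along $v+sh$. Since $\beta''\geq0$,
\[
\frac{d^2}{ds^2}\Big|_{s=0}F(v+sh)\geq\sum_{j,\pm}\Bigl(\int w_j^\pm\,q''_{v_j^\pm}(h_j^\pm)+2\eta\|h_j^\pm\|_*^2\Bigr),
\]
where $w_j^\pm=K\rho\,\beta'(Kr_j^\pm)$ for $j<m$ and $w_m^\pm=0$. By tameness, $|r_j^\pm|\leq C$ and $|\nabla r_j^\pm|\leq C(1+|\nabla^2v_j^\pm|)$. The nonnegative functions $w_j^\pm$ obey bounds of the same kind. Lemma~\ref{lemma2}, with a larger $B$, applies to each summand. Hence at every point of $\mathcal C$ the second variation of $F$ has index at most
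\[
N=m+2(m+1)\bigl(C(2+\kappa^2D^2)\bigr)^{(1+\epsilon)/\kappa} .
\]

\smallskip
\emph{Conclusion.} Subdivide $X$ barycentrically many times, and replace $\Psi$ by the piecewise linear map with the same values at the vertices. The new map is equivariant and uniformly $C^2$-close to $\Psi$, so $F<0$ on its image. The values at the vertices span a finite dimensional invariant polytope $\Pi\subset\mathcal C$, on which $F$ is smooth. Lemma~\ref{top} gives $p\leq N$. Since $(1+\epsilon)/\kappa\geq\frac12$, this contradicts the hypothesis on $p$ once its constant is large enough.
\end{proof}

\subsection*{Remarks and questions}
The folding map from $\Torus^n$ to the cube $[0,\pi]^n$ is $1$-Lipschitz and preserves normalized volume. So the conclusion of theorem~\ref{main} also holds for this cube.

We have proved the comparison \eqref{eq:comparison} only asymptotically, and only for $\log n\ll\log p\ll n$. It also holds for $p=1$, and for fixed $M$ as $p\to\infty$ by the Weyl law and Bishop's inequality. Does it hold for all $p$?

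The sweepouts in the appendix have normalized area close to $\sqrt{\lambda/2\pi}$, where $\lambda$ is the eigenvalue of the random eigenfunctions used. If this value remained optimal as $p\to\infty$, the constant in the Weyl law of \cite{lmn} would be asymptotic to $\sqrt{n/e}$. Our method does not prove this. Lemma~\ref{lemma1} loses a factor $C^d$ in the number of parameters, which is harmless only when $d\ll n$.

Our argument is specific to hypersurfaces. Is there an integrand that plays the role of $q$ for cycles of higher codimension?

\subsection{Appendix: Sweepouts by random eigenfunctions}
We find a large space of functions in which no zero set is much larger than the average one. The argument follows V.~Milman's proof of Dvoretzky's theorem. The use of stable zeros to obtain concentration is an idea of Nazarov and Sodin~\cite{ns}.

Let $\mathcal H$ be an $N$-dimensional space of real analytic functions on a sphere or a torus. Let $P=N^{-1/2}\sum\zeta_ie_i$, where $(e_i)$ is an $L^2(\mu)$-orthonormal basis of $\mathcal H$ and the $\zeta_i$ are independent standard normal variables. Let $\gamma\colon\Reals/2\pi\ZZ\to M$ be a random loop, each point of which has law $\mu$. Assume that for every $\gamma$ the process $P\circ\gamma$ is a stationary trigonometric polynomial of degree at most $m$, with variance $1$, whose derivative has variance $a_\gamma^2\geq1$. Write $\#g$ for the number of zeros of such a polynomial $g$, with the convention $\#0=2m$.

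\begin{lemma}\label{lem:random}
For every $\epsilon\in(0,1)$ there is a $c>0$ such that, if $p+1\leq c\,m^{-17}N$, then $\mathcal H$ has a $(p+1)$-dimensional subspace whose nonzero elements $f$ all satisfy $\EE_\gamma\#(f\circ\gamma)\leq2\EE_\gamma a_\gamma+3\epsilon$.
\end{lemma}
\begin{proof}
Let $\|\cdot\|$ be the normalized $L^2$ norm on the circle. Polynomials of degree at most $m$ satisfy $\|g^{(j)}\|_\infty\leq2m^{j+1}\|g\|$. Put $L=1344\,m^8/\epsilon^2$ and
\[
\psi(g)=\sup_{\tilde g}\bigl(\#\tilde g-L\|g-\tilde g\|\bigr),
\]
where $\tilde g$ ranges over these polynomials. Then $\psi$ is $L$-Lipschitz and $\#g\leq\psi(g)\leq2m$. If $\psi(g)>\#g$, then some polynomial within distance $2m/L$ of $g$ has a multiple zero. In that case $|g|$ and $|g'|$ are both at most $\tau=4m^3/L$ at some point.

Fix $\gamma$, and put $g=P\circ\gamma$ and $A=2m/\epsilon$. The probability that $\|g\|>A$ is at most $A^{-2}$. If $\|g\|\leq A$ and $\psi(g)>\#g$, then $|g|,|g'|\leq2\tau$ at some point of a fixed grid with at most $14m^3A/\tau$ points. At each grid point this has probability at most $3\tau^2$, because $g$ and $g'$ are independent there, with variances at least $1$. Thus
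\[
\PP\bigl(\psi(g)>\#g\bigr)\leq A^{-2}+42m^3A\tau\leq\frac\epsilon{2m} .
\]
Rice's formula gives $\EE\#g=2a_\gamma$, so $\EE\psi(g)\leq2a_\gamma+\epsilon$.

The function $\Theta(f)=\EE_\gamma\psi(f\circ\gamma)$ is $L$-Lipschitz on $\mathcal H\subset L^2(\mu)$. By Gaussian concentration, $\Theta(P)>2\EE a_\gamma+2\epsilon$ with probability at most $\exp(-\epsilon^2N/2L^2)$. Take independent copies $P^0,\dots,P^p$ of $P$; almost surely they are linearly independent. For each $z\in\Sphere^p$, the function $f_z=\sum z_iP^i$ has the law of $P$. With probability at least $1-e^{-N/2}$, the linear map $z\mapsto f_z$ has norm at most $3$. The sphere $\Sphere^p$ has an $\epsilon/3L$-net with at most $(1+6L/\epsilon)^{p+1}$ points, and for small $c$ this is at most $\exp(\epsilon^2N/4L^2)$. So with positive probability $\Theta(f_z)\leq2\EE a_\gamma+3\epsilon$ for all $z$.
\end{proof}

For $f\neq0$, the polynomial $f\circ\gamma$ is almost surely nonzero. So the lemma bounds the true mean number of crossings of the zero set of $f$.

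\begin{proof}[Proof of theorem~\ref{widths}]
It suffices to prove both bounds with errors $O(\epsilon)$, for small $\epsilon$. Put $b=\log(n/\log p)\geq\log(1/\delta)$. Then
\[
\log p=bd,\qquad n/d=be^b,\qquad1/\delta\leq d\leq\delta n .
\]
For any constant $C$ we have $(Cn/d)^{(1-\epsilon)d}\leq p$ once $\delta$ is small. The lower bound therefore follows from corollary~\ref{cor:width}, applied with $(1-\epsilon)d$.

For the upper bounds put $k=\lceil(1+\epsilon)d\rceil\leq3d$. In both cases below, $N\geq(n/k)^k\geq p\,(b/3)^k$ and $m\leq C(\epsilon)k$. So lemma~\ref{lem:random} applies when $\delta$ is small. We take $E_z=\{f_z>0\}$, where $f_z$ runs over the unit sphere of the subspace that it provides.

On the unit sphere $\Sphere^n$, let $\mathcal H$ consist of the spherical harmonics of degree $k$, so that $N\geq\binom{n+k-1}k$. Let $\gamma$ be a uniformly random great circle. Then $m=k$ and $a_\gamma^2=k(k+n-1)/n\leq(1+3\delta)k$. By Crofton's formula,
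\[
\area(\partial E_z)\leq\tfrac12\vol(\Sphere^{n-1})\,\EE_\gamma\#(f_z\circ\gamma)\leq(1+O(\epsilon))\sqrt d\,\vol(\Sphere^{n-1}).
\]
Since $\vol(\Sphere^{n-1})/\vol(\Sphere^n)\leq\sqrt{n/2\pi}$, scaling to radius $\sqrt{n-1}$ gives the claim.

On $\Torus^n$, let $\mathcal H$ be spanned by $\cos\langle\xi,x\rangle$ and $\sin\langle\xi,x\rangle$, where $\xi\in\{-1,0,1\}^n$ has exactly $k$ nonzero entries. Then $N=2^k\binom nk$. Let $Z_1,\dots,Z_n$ be independent standard normal variables and let $K=K(\epsilon)\geq1$ be large. Round $KZ_i$ to the nearest odd integer and truncate symmetrically at a large integer $C(\epsilon)$. This gives independent symmetric nonzero integers $\theta_i$ with $\EE(\theta_i-KZ_i)^2\leq\epsilon^2K^2$. Let $\gamma(s)=x+s\theta$ with $x$ uniform. We can take $m=C(\epsilon)k$, and $a_\gamma^2=k|\theta|^2/n\geq1$, so $\EE a_\gamma\leq(1+\epsilon)K\sqrt k$. Every unit vector $\nu$ satisfies $\EE|\langle\theta,\nu\rangle|\geq K(\sqrt{2/\pi}-\epsilon)$. Taking $\nu$ to be the normal of $\partial E_z$, the area formula gives
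\[
2\pi K\bigl(\sqrt{2/\pi}-\epsilon\bigr)\frac{\area(\partial E_z)}{\vol(\Torus^n)}\leq\EE_\gamma\#(f_z\circ\gamma)\leq2(1+\epsilon)K\sqrt k+3\epsilon,
\]
which is the claim.

In both cases the zero sets have measure zero, so the sets $E_z$ vary continuously in $L^1$ and $E_{-z}$ is the complement of $E_z$ up to a null set. The same integral formulas bound the area of $\partial E_z$ in a ball by a constant times the probability that $\gamma$ meets the ball. This tends to zero uniformly with the radius, so the sets $E_z$ form a $p$-sweepout.
\end{proof}

\end{document}
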